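\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand\defin[1]{{\it{#1}}}

\begin{document}

\title[Ordinary points of real arrangements]
{Ordinary points of real arrangements with at least 26000 lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An old conjecture of Dirac and Motzkin says that $n$ real lines, not all
concurrent, have at least $\lfloor n/2\rfloor$ ordinary intersection points.
Green and Tao proved it for $n$ beyond an unspecified threshold. We prove that
for $n\geq 26000$, the numbers $t_k$ of $k$-fold points satisfy
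$\sum_k |k-3|\,t_k\geq n-3$, and we find the cases of equality. In particular,
the Dirac--Motzkin conjecture holds, and the orchard problem is solved, for
every $n\geq 26000$. The conjecture for smaller $n$ is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

By a \defin{real arrangement} we mean a finite set of lines in $\R\PP^2$ which
do not all pass through one point. Its simplest invariants are the number $n$
of lines and the numbers $t_k$ of points lying on exactly $k$ lines. The points
counted by $t_2$ are called \defin{ordinary}, and those counted by $t_3$ are
called \defin{triple}.

Melchior \cite{Me} showed that $t_2\geq 3$. The conjecture attributed to Dirac
\cite{Di} and Motzkin \cite{Mo} is that $t_2\geq\lfloor n/2\rfloor$. For even
$n$ this would be sharp, by an example of B\"or\"oczky (see \cite{CM}). Kelly
and Moser \cite{KM} proved that $t_2\geq 3n/7$. Csima and Sawyer \cite{CS}
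improved this to $t_2\geq 6n/13$ for $n\neq 7$.

A companion question is the \defin{orchard problem}, which asks for the largest
possible value of $t_3$. Burr, Gr\"unbaum and Sloane \cite{BGS} gave examples
with $t_3=\lfloor n(n-3)/6\rfloor+1$ for every $n$.

In 2013, Green and Tao \cite{GT} solved both problems for all sufficiently
large $n$. Their structure theorem for configurations with $t_2\leq Kn$ applies
when $n\geq\exp\exp(CK^C)$, where $C$ is an unspecified constant. We know of no
numerical threshold in the literature. The conjecture for all $n$ is still
open; see \cite{LS} for a recent account.

\medskip

Our aim is to prove both results above a moderate, explicit threshold. We deduce
them from one inequality: if $n\geq 26000$, then
\begin{equation}\label{main}
t_2+\sum_{k\geq 4}(k-3)\,t_k\ \geq\ n-3 .
\end{equation}
This falls short of the full conjecture, since it says nothing new about
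arrangements with fewer lines. It confines any counterexample to the range
$n<26000$. Together with \cite{CS}, it gives $t_2>n/2-1000$ for every $n$.

The starting point is due to Green and Tao. By Melchior's identity, an
arrangement with few ordinary points looks like the triangular lattice almost
everywhere. By Chasles' theorem, the lines of a piece of this lattice are dual
to points of a cubic curve. They go on to cover the dual set by several cubics,
and then reduce to one cubic by tools from additive combinatorics. We replace
this part by a double count. We choose the conic or cubic containing the most
points, and show that each point off this curve accounts for many places where
the lattice breaks. The last step is a short self-correction argument in the
group of the cubic, of the kind used in \cite{BLR}.

\medskip

In Section \ref{objects} we describe the cell decomposition of an arrangement,
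and count the places where it differs from the triangular lattice. In Section
\ref{cubics} we recall some facts on cubic curves, and attach a cubic to every
good vertex. In Section \ref{onecubic} we show that, unless (\ref{main}) holds
strictly, one cubic contains all but a few hundred points of the dual set. Such
sets are classified in Section \ref{close}. The main theorem and its
corollaries are given in Section \ref{results}.

\section{The combinatorics of a real arrangement}\label{objects}

Throughout, $\cL$ is a real arrangement of $n$ lines.

\subsection{The dual set}

Let $P$ be the set of $n$ points dual to the lines of $\cL$. We write $p^*$ for
the line of $\cL$ dual to $p\in P$. A $k$-fold point of $\cL$ corresponds to a
line containing exactly $k$ points of $P$. Such a line is called ordinary if
$k=2$. We put
$$t=t_2,\qquad h=\sum_{k\geq 4}(k-3)\,t_k .$$
Two consequences of this definition will be used often.

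\begin{rem}\label{hfacts}
Any $j$ lines contain at most $h+3j$ points of $P$ altogether. Also,
$\sum_{k\geq 4}k\,t_k\leq 4h$.
\end{rem}

\subsection{The cell decomposition}

The lines of $\cL$ divide $\R\PP^2$ into vertices, edges and faces, and every
face has at least three sides. Let $f_j$ be the number of faces with $j$ sides,
and let $\varphi=\sum_{j\geq 4}(j-3)f_j$. The number of edges is
$\sum k\,t_k=\frac12\sum j f_j$. Thus Euler's formula gives Melchior's identity
\cite{Me}:
\begin{equation}\label{melchior}
t=3+h+\varphi .
\end{equation}

\subsection{Good vertices and runs}

Two vertices are \defin{neighbors} if they are the ends of an edge.

\begin{defn}
A vertex is {\rm regular} if it is triple, the six faces around it are
triangles, and its six neighbors are triple. It is {\rm good} if it and its six
neighbors are regular. A {\rm run} on a line of $\cL$ is a maximal sequence of
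consecutive good vertices of that line.
\end{defn}

We denote by $B$ the total number of runs on all the lines.

\begin{lem}\label{count}
\begin{enumerate}
\item At most $48t$ triple vertices are not good.
\item If every line has a vertex which is not good, then $B\leq 42t$.
\end{enumerate}
\end{lem}

\begin{proof}
A triple vertex $z$ which is not regular is of one of two types. It is of the
first type if all its faces are triangles and it has a neighbor which is not
triple. It is of the second type if it lies on a face which is not a triangle.
Let $\alpha$ and $\beta$ be the numbers of vertices of the two types. Then
$$\alpha\leq 4t+\sum_{k\geq 4}2k\,t_k\leq 4t+8h,\qquad
\beta\leq\sum_{j\geq 4}jf_j\leq 4\varphi .$$
By (\ref{melchior}), $\alpha+2\beta\leq 12t$.

If $z$ is of the first type, then three consecutive neighbors of $z$ are not
regular: the one which is not triple, and the two next to it. If $z$ is of the
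second type, then two consecutive neighbors are not regular, namely those on
the large face. Call the remaining three or four neighbors the
\defin{outer} neighbors of $z$.

A triple vertex which is not good is either not regular, or is an outer
neighbor of a vertex of one of the two types. So there are at most
$4\alpha+5\beta\leq 48t$ such vertices. This proves (1).

For (2), each run has two ends. An end is an edge leading from a good vertex
$v$ to a vertex $w$ which is not good, and such an edge is an end of only one
run. The vertex $w$ is regular, so it is an outer neighbor of a triple vertex
$z$ which is not regular. Fix $z$ and $w$. The good vertex $v$ is neither $z$
nor a neighbor of $z$, which leaves three edges at $w$.

Suppose that $w$ is the first or the last outer neighbor of $z$ in the cyclic
order. Then $z$ and $w$ span a triangle with a vertex $y$ which is not regular.
One of the three edges leads to a neighbor of $y$, so only two remain. Hence
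$z$ accounts for at most $2+3+2$ ends if it is of the first type, and at most
$2+3+3+2$ if it is of the second. We get $2B\leq 7\alpha+10\beta\leq 84t$.
\end{proof}

\section{Cubic curves}\label{cubics}

All curves are defined over $\R$, and a cubic may be reducible. In this section
we assume that $n\geq 10$.

\subsection{Classical facts}

We use B\'ezout's theorem freely. We also need the following two results.

\begin{thm}[Chasles; see \cite{EGH}]\label{chasles}
Suppose that two cubics, each a union of three lines, meet in exactly nine
points. Then every cubic through eight of these points passes through the
ninth.
\end{thm}

In this situation, the cubics through the nine points form exactly the pencil
spanned by the two given ones. Indeed, such a cubic which passes through a
fourth point of one of the six lines contains that line, and hence also the
other two lines of the same triple. It follows that exactly one cubic passes
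through the nine points and any given tenth point.

\begin{prop}[see {\cite[Sections 2 and 7]{GT}}]\label{group}
Consider one of the following two cases.
\begin{enumerate}
\item[(I)] $\ga$ is an irreducible cubic, and $\Ga_1=\Ga_2$ is its set of smooth
real points.
\item[(II)] $\ga=C\cup\ell$, where $C$ is a smooth conic with real points and
$\ell$ is a line; $\Ga_1=C\setminus\ell$ and $\Ga_2=\ell\setminus C$.
\end{enumerate}
Then $\Ga_1$ and $\Ga_2$ can be identified with an abelian group $G$ so that
the following holds. For $x,x'\in\Ga_1$ and $y\in\Ga_2$, we have $x+x'+y=0$ if
and only if some line meets $\ga$ in $x,x',y$, counted with multiplicity. In
case {\rm (I)} the two identifications are the same.

The group $G$ is one of $\R/\Z$, $\R/\Z\times\Z/2$, $\R$, $\R\times\Z/2$. In
case {\rm (II)} it is $\R/\Z$ if $\ell$ has no real point on $C$, and otherwise
it is one of the last two.
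\end{prop}

In particular, an equation $2x=c$ has at most four solutions in $G$, and
$3x=0$ has at most three.

We put $\kappa=6$ in case (I) and $\kappa=2$ in case (II). Any point of the
plane lies on the tangents at no more than $\kappa$ points of $\Ga_1$, since
the points of tangency lie on its polar curve.

\subsection{The cubic of a good vertex}\label{hexagon}

Let $v$ be a good vertex. The faces around $v$ and its neighbors are the image
of a hexagon of side $2$ in the triangular lattice. We label the $19$ vertices
of this hexagon by the integer triples
\begin{equation}\label{triples}
(i,j,k),\qquad i+j+k=0,\qquad |i|,|j|,|k|\leq 2,
\end{equation}
with $v=(0,0,0)$.

All these vertices are triple, and opposite edges at a triple vertex lie on the
same line. So there are points $a_i,b_j,c_k\in P$ such that the lines through
the vertex $(i,j,k)$ are exactly $a_i^*,b_j^*,c_k^*$.

These $15$ points are distinct. Indeed, the five vertices of the hexagon on a
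line through $v$ are distinct, since otherwise that line would have at most
four vertices, all triple, and $n\leq 9$. Any two of the $15$ lines either meet
at a vertex (\ref{triples}), where three different lines cross, or cross one of
the lines through $v$ at different vertices.

\begin{lem}\label{cubicv}
There is a unique cubic $\ga_v$ through the $15$ points $a_i,b_j,c_k$. If $v$
and $w$ are good neighbors, then $\ga_v=\ga_w$.
\end{lem}

\begin{proof}
Let $w=(i,j,k)$ be $v$ or one of its neighbors. Let $H(w)$ consist of the nine
points $a_{i'},b_{j'},c_{k'}$ whose indices differ by at most $1$ from $i,j,k$,
respectively. The six neighbors of $w$ fall into two alternating triples. These
are dual to two triples of lines, which meet exactly in $H(w)$. So Theorem
\ref{chasles} applies to $H(w)$.

Let $\ga_v$ be the unique cubic through $H(v)$ and $a_2$. Apply Theorem
\ref{chasles} successively at
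$$(1,-1,0),\quad (1,0,-1),\quad (0,1,-1),\quad (-1,1,0),\quad (-1,0,1).$$
We find that $\ga_v$ contains $b_{-2},c_{-2},b_2,a_{-2},c_2$, in this order.

If $w$ is a good neighbor of $v$, then $\ga_v$ and $\ga_w$ both contain the
eleven points of $H(v)\cup H(w)$. Hence they coincide.
\end{proof}

Thus every run on $q^*$ has a cubic. It contains $q$, and every $p\in P$ such
that $p^*$ passes through a vertex of the run.

\subsection{Cubics containing a given conic}

We start with a simple observation. Suppose that elements $A_i,B_j,C_k$ of an
abelian group are given, and that $A_i+B_j+C_k$ has the same value for all the
triples (\ref{triples}). Comparing neighboring triples gives
$A_{i+1}-A_i=B_1-B_0$ for $-2\leq i\leq 1$. So the $A_i$ form an arithmetic
progression. By symmetry, so do the $B_j$ and the $C_k$.

\begin{lem}\label{axis}
Let $C$ be a smooth conic, and let $p\in P\cap C$. There is a line $\ell(p)$
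with the following property: if $v$ is a good vertex on $p^*$ and $\ga_v$
contains $C$, then $\ga_v=C\cup\ell(p)$.
\end{lem}

\begin{proof}
If there is no such vertex, any line will do. Otherwise write
$\ga_v=C\cup\ell$, and label the hexagon of $v$ so that $p=a_0$.

Each of the $19$ collinear triples $a_i,b_j,c_k$ has a point on
$\ell\setminus C$, and each point belongs to at most five triples. So $\ell$
contains at least four points of $P$, and it is not the line of any triple.
Hence every triple has exactly one point on $\ell\setminus C$, and two on
$C\setminus\ell$.

Apply the observation above to the indicator function of $\ell$. A progression
of five integers from $\{0,1\}$ is constant. So one of the three families lies
on $\ell$, and the other two lie on $C$. We may assume that the $a_i$ and the
$b_j$ are on $C$.

Now apply the observation in the group $G$ of Proposition \ref{group}. We get
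$a_i=a_0+i\delta$, where $2\delta\neq 0$ since $a_1\neq a_{-1}$. The chords
$a_{-2}a_1$ and $a_{-1}a_0$ meet at the point $-2a_0+\delta$ of $\ell$. The
chords $a_{-1}a_2$ and $a_0a_1$ meet at the point $-2a_0-\delta$ of $\ell$.
These two points are distinct. Therefore $\ell$ is determined by the sequence
$a_{-2},\dots,a_2$, and reversing the sequence gives the same line.

It remains to show that $a_{-2},\dots,a_2$ are consecutive points of $P\cap C$
along $C$. Fix $i$ with $-2\leq i\leq 1$. For $j=0$, and for at least one of
$j=\pm1$, the lines $a_i^*$ and $a_{i+1}^*$ cross $b_j^*$ at the two ends of an
edge. Projection from $b_j$ identifies $C$ with the pencil of lines through
$b_j$. So one of the two open arcs of $C$ between $a_i$ and $a_{i+1}$ contains
no point of $P$, except possibly $b_j$.

Since $C$ contains at least ten points of $P$, both values of $j$ give the same
arc. This arc then contains no point of $P$, as required.
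\end{proof}

\section{A cubic through almost all the points}\label{onecubic}

In this section and the next one we assume that
\begin{equation}\label{assume}
n\geq 26000,\qquad t+h\leq n-3 .
\end{equation}
Put $g=n-h-3$. By (\ref{melchior}) we have $h\leq t-3$. Together with
(\ref{assume}), this gives
\begin{equation}\label{gbounds}
g\geq t,\qquad g\geq n/2 .
\end{equation}

\begin{prop}\label{almost}
One of the following holds.
\begin{enumerate}
\item[(I)] All but at most $499$ points of $P$ are smooth points of one
irreducible cubic.
\item[(II)] There are a smooth conic $C$ and a line $\ell$ such that all but at
most $376$ points of $P$ lie on exactly one of them. At least $n/2-376$ points
of $P$ lie on $C\setminus\ell$.
\end{enumerate}
\end{prop}

Suppose first that all the vertices of some line of $\cL$ are good. Then $P$
lies on a cubic, by Lemma \ref{cubicv}. By Remark \ref{hfacts} and
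(\ref{gbounds}), three lines cannot contain $n-1$ points of $P$, and one line
contains at most $n/2$. The proposition follows in this case. For the rest of
the section we may therefore use the bound $B\leq 42t$ of Lemma \ref{count}.

\subsection{The richest curve}

Let $M$ be the largest number of points of $P$ on a curve of degree $2$ or $3$
which is irreducible over $\R$.

\begin{lem}\label{rich}
$M\geq 603$.
\end{lem}

\begin{proof}
We count the ordered pairs $(q,p)$ of distinct points of $P$, according to the
vertex $v=q^*\cap p^*$.

At most $2t+6\cdot 48t=290t$ pairs have $v$ ordinary, or triple and not good.

Next consider the pairs where $v$ has multiplicity at least $4$, or where $v$
is good and $p$ lies on a linear component of $\ga_v$. Suppose that $q^*$
carries $r_q$ vertices of multiplicity at least $4$, and $B_q$ runs. Then all
such $p$ lie on at most $r_q+3B_q$ lines. By Remark \ref{hfacts}, the number of
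these pairs is at most
$$\sum_q\,(h+3r_q+9B_q)\leq nh+12h+9B .$$

In every remaining pair, $v$ is good and $p$ lies on the unique nonlinear
component of $\ga_v$. Each run accounts for at most $M$ such pairs. Altogether,
$$n(n-1-h)\leq 290t+12h+(9+M)B\leq(680+42M)\,t .$$
Since $n-1-h>t$, we get $42M\geq n-680\geq 25320$.
\end{proof}

Fix a curve $C$ which attains this maximum. Since it has more than one real
point, $C$ is a smooth conic or an absolutely irreducible cubic. Let $d$ be its
degree.

Call $(p,q)$ a \defin{mixed pair} if $p\in P\cap C$ and $q\in P\setminus C$.
There are $M(n-M)$ mixed pairs. A mixed pair is \defin{covered} if the vertex
$v=p^*\cap q^*$ is good and $\ga_v$ contains $C$.

\begin{lem}\label{mixed}
The number of mixed pairs which are not covered is at most $487t$ if $d=3$, and
at most $357t$ if $d=2$.
\end{lem}

\begin{proof}
An ordinary vertex gives at most one mixed pair, and a triple vertex at most
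two. A vertex of multiplicity $k\geq 4$ gives at most $dk$, since a line meets
$C$ in at most $d$ points. So the vertices which are not good give at most
$t+96t+4dh$ mixed pairs.

If the cubic of a run on $q^*$ does not contain $C$, then it meets $C$ in at
most $3d$ points. Hence the good vertices give at most $3dB$ mixed pairs which
are not covered. The total is at most $(97+130d)\,t$.
\end{proof}

\subsection{The case of a cubic}

Suppose that $d=3$. No mixed pair $(p,q)$ is covered, since $\ga_v$ contains
$q$ and $C$ does not. So
$$M(n-M)\leq 487t\leq 487n .$$
For $603\leq M\leq n-603$ the left side is at least $603(n-603)>487n$. By Lemma
\ref{rich} we conclude that $M>n-603$. Then
$$n-M\leq\frac{487n}{n-603}<499 .$$
The curve has at most one singular point, so case (I) of Proposition
\ref{almost} holds.

\subsection{The case of a conic}

Suppose that $d=2$. If $(p,q)$ is covered, then $q\in\ell(p)$ by Lemma
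\ref{axis}. By Lemma \ref{mixed}, some $p\in P\cap C$ belongs to at most
$357t/M$ mixed pairs which are not covered. Put $\ell=\ell(p)$, and let $s_0$
be the number of points of $P$ outside $C\cup\ell$. Then
$$Ms_0\leq 357t\leq 357g .$$
The line $\ell$ contains at most $h+3$ points of $P$, so $s_0\geq g-M$. Thus
$M(g-M)\leq 357g$.

Recall that $g\geq 13000$. For $603\leq M\leq g-603$ we would have
$M(g-M)\geq 603(g-603)>357g$. Hence $M>g-603$, and
$$s_0\leq\frac{357g}{g-603}<375 .$$
It follows that $M\geq g-374\geq n/2-374$. At most two points lie on
$C\cap\ell$, so case (II) holds. This completes the proof of Proposition
\ref{almost}.

\section{Sets which are close to a cubic}\label{close}

We keep the assumption (\ref{assume}). Let $\ga$ be the cubic given by
Proposition \ref{almost}, and use the notation of Proposition \ref{group}. Put
$$X=P\cap\Ga_1,\qquad Y=P\cap\Ga_2,\qquad S=P\setminus(X\cup Y),$$
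and let $m=|X|$ and $s=|S|$. In case (I) we have $X=Y$, and we put $m'=0$. In
case (II) we put $m'=|Y|$. In both cases,
\begin{equation}\label{sizes}
n=m+m'+s,\qquad h\geq m'-3 .
\end{equation}

In case (I), $s\leq 499$ and $m\geq n-499\geq 25501$. In case (II), $s\leq 376$
and $m\geq n/2-376\geq 12624$. So in both cases
\begin{equation}\label{slack}
m\geq 0.48\,n,\qquad (\kappa+2)s+253\leq m/6 .
\end{equation}
In particular, $s\leq m/24$.

\subsection{Open secants}

A \defin{secant} is a line which meets $\ga$ in points $x,x'\in\Ga_1$ and
$y\in\Ga_2$, counted with multiplicity. Every line through two points of
$\Ga_1\cup\Ga_2$ is a secant, except for $\ell$ in case (II).

\begin{defn}
A secant is {\rm open} if its three points on $\ga$ are distinct and exactly
two of them belong to $P$. A point of $\Ga_1\cup\Ga_2$, whether or not it
belongs to $P$, is {\rm heavy} if it lies on more than $m/6$ open secants.
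\end{defn}

An open secant is an ordinary line unless it contains a point of $S$. Hence a
heavy point lies on more than $m/6-s\geq m/8$ ordinary open secants. Each such
line contains three points of $\Ga_1\cup\Ga_2$, and there are at most $n$
ordinary lines. So the number of heavy points is at most $24n/m\leq 50$.

\begin{lem}\label{closure}
Let $x,x'\in\Ga_1$ and $y\in\Ga_2$ satisfy $x+x'+y=0$, and suppose that none of
them is heavy. If two of the three terms belong to $P$, then so does the third.
\end{lem}

\begin{proof}
Let $f\in X\cup Y$ be a point which is not heavy, and consider the injection
$u\mapsto -f-u$. If $f\in X$, it sends all but at most $m/6+1$ points of $X$
into $Y$, and all but at most $m/6+1$ points of $Y$ into $X$. If $f\in Y$, it
sends all but at most $m/6+1$ points of $X$ into $X$. Indeed, every exception
other than $u=f$ gives a different open secant through $f$.

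Suppose first that $x,x'\in X$ and $y\notin Y$. Choose $z\in X$ such that
$y_0=-x-z$ lies in $Y$, and neither $z$ nor $y_0$ is heavy. This excludes at
most $m/6+101$ values of $z$, so it is possible. For $w\in X$ put
$$w_1=-y_0-w,\qquad y_1=-x'-w_1,\qquad w'=-z-y_1 .$$
For all but at most $m/2+3$ values of $w$ we have $w_1\in X$, $y_1\in Y$ and
$w'\in X$. Moreover, $w+w'=x+x'=-y$, and $w=w'$ for at most four values of $w$.
So $y$ lies on at least $(m/2-7)/2>m/6$ open secants, a contradiction.

This proves the lemma in case (I), where the three terms play the same role. In
case (II) it remains to consider $x\in X$, $y\in Y$ and $x'\notin X$. As
before, choose $z\in X$ such that $z'=-y-z$ lies in $X$, and neither $z$ nor
$z'$ is heavy. For $w\in X$ put
$$y_1=-z-w,\qquad w_1=-x-y_1,\qquad y'=-z'-w_1 .$$
For all but at most $m/2+3$ values of $w$ we have $y'\in Y$. Since
$w+y'=x+y=-x'$, the point $x'$ lies on at least $m/2-3>m/6$ open secants. This
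is again a contradiction.
\end{proof}

\subsection{Tangent lines}

The tangent at $x\in X$ meets $\ga$ in $x$, $x$ and $-2x$. By Lemma
\ref{closure} it is an ordinary line, except possibly in the following cases:
\begin{itemize}
\item $x$ or $-2x$ is heavy. This happens for at most $50+4\cdot 50$ values of
$x$.
\item We are in case (I), and $3x=0$. This happens for at most three values.
\item The tangent contains a point of $S$. This happens for at most $\kappa s$
values.
\end{itemize}
Different points of $X$ have different tangents. So at least $m-\kappa s-253$
of these tangents are ordinary lines which avoid $S$.

\begin{lem}\label{noheavy}
There are no heavy points.
\end{lem}

\begin{proof}
A tangent is not an open secant. By (\ref{assume}) and (\ref{sizes}),
$$t\leq n-3-h\leq m+s .$$
So the number of ordinary open secants is at most $(\kappa+1)s+253$. By
(\ref{slack}), this is at most $m/6-s$. A heavy point would lie on more
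ordinary open secants than that.
\end{proof}

The conclusion of Lemma \ref{closure} therefore holds without exception:
\begin{equation}\label{closed}
-X-X\subseteq Y,\qquad -X-Y\subseteq X .
\end{equation}

\subsection{Points off the cubic}

\begin{lem}\label{noS}
The set $S$ is empty.
\end{lem}

\begin{proof}
Suppose that $q\in S$. A line contains at most three points of $X$, so at least
$m/3$ lines join $q$ to points of $X$. Discard those which contain another
point of $S$, and those which are tangent to $\Ga_1$. At least
$m/3-s-\kappa$ lines remain, and in case (II) none of them is $\ell$.

Suppose that one of the remaining lines is not ordinary. Then it contains two
points of $X\cup Y$, so it is a secant. Its three points on $\ga$ are distinct,
and they belong to $P$ by (\ref{closed}). With $q$, it has at least four points
of $P$. Thus each of the remaining lines contributes at least $1$ to $t+h$.

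We add the ordinary tangents which avoid $S$, and in case (II) the contribution
of $\ell$ to $h$. Using (\ref{sizes}) and (\ref{slack}), we get
\begin{eqnarray*}
t+h &\geq& (m/3-s-\kappa)+(m-\kappa s-253)+(m'-3)\\
    &=& n-3-\kappa+m/3-\bigl((\kappa+2)s+253\bigr)\\
    &\geq& n-9+m/6 .
\end{eqnarray*}
This contradicts (\ref{assume}).
\end{proof}

\section{Arrangements with at least 26000 lines}\label{results}

We first describe the extremal examples by their dual sets.

A \defin{B\"or\"oczky set} is a projective image of the following set of $2m$
points: the vertices of a regular $m$-gon, together with the $m$ points at
infinity in the directions of its sides and diagonals. For $m\geq 3$ its
ordinary lines are the $m$ tangents to the circumscribed circle at the
vertices. So $t=m$ and $h=m-3$.

A \defin{cubic group} is a finite subgroup of the group $G$ of an irreducible
cubic, as in Proposition \ref{group}. If its order $n$ is divisible by $3$,
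then its ordinary lines are the tangents at the $n-3$ points with $3x\neq 0$.
So $t=n-3$ and $h=0$.

\begin{thm}\label{mainthm}
Every real arrangement of $n\geq 26000$ lines satisfies
$$t_2+\sum_{k\geq 4}(k-3)\,t_k\ \geq\ n-3 .$$
Equality holds if and only if the dual set is a B\"or\"oczky set, or a cubic
group of order divisible by $3$.
\end{thm}

\begin{proof}
We have seen that these examples give equality. Conversely, suppose that
$t+h\leq n-3$. By Section \ref{close}, $P=X\cup Y$ and (\ref{closed}) holds.

In case (I), no line contains four points of $P$, so $h=0$. The ordinary lines
are the tangents at the points $x\in X$ with $3x\neq 0$. Since $t\leq n-3$, the
equation $3x=0$ has three solutions in $X$, and one of them is $0$. Now
(\ref{closed}) gives $-X=X$ and $X+X\subseteq X$. So $X$ is a subgroup, and it
has an element of order $3$.

In case (II), (\ref{closed}) gives $|X|=|Y|=|X+X|=n/2$. For $x_0\in X$, the set
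$K=X-x_0$ contains $0$ and satisfies $|K+K|=|K|$. So $K$ is a subgroup of order
$n/2$. The groups $\R$ and $\R\times\Z/2$ have no such subgroup, so $\ell$ has
no real point on $C$.

After a projective transformation, $C$ is a circle and $\ell$ is the line at
infinity. Two chords are then parallel exactly when the sums of their ends in
$G$ agree. So the map $x\mapsto c-x$ is a reflection of the circle for every
$c\in G$, and the translations of $G$ are rotations. Hence $X$ is a regular
polygon, and $Y=-X-X$ is the set of directions of its chords. Thus $P$ is a
B\"or\"oczky set.
\end{proof}

\begin{cor}\label{DM}
A real arrangement of $n\geq 26000$ lines has at least $n/2$ ordinary points.
Equality holds only for the duals of B\"or\"oczky sets. For every $n$, a real
arrangement of $n$ lines has more than $n/2-1000$ ordinary points.
\end{cor}

\begin{proof}
By (\ref{melchior}), $2t-3\geq t+h$. So the first two statements follow from
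Theorem \ref{mainthm}. For $n<26000$ and $n\neq 7$, the theorem of Csima and
Sawyer \cite{CS} gives $t\geq n/2-n/26>n/2-1000$. The case $n=7$ is trivial.
\end{proof}

\begin{cor}\label{orchard}
For $n\geq 26000$, the largest possible number of triple points of $n$ real
lines is $\lfloor n(n-3)/6\rfloor+1$.
\end{cor}

\begin{proof}
Counting pairs of lines, we get
$$\binom n2=\sum_k\binom k2t_k\ \geq\ 3t_3+t+h\ \geq\ 3t_3+n-3 .$$
Hence $t_3\leq n(n-3)/6+1$. The bound is attained by the examples of
\cite{BGS}.
\end{proof}

Some lower bound on $n$ is needed in Theorem \ref{mainthm}. The arrangement of
$7$ lines in \cite{KM} has $t=3$ and $h=0$, and the arrangement of $13$ lines
in \cite{CM} has $t=6$ and $h=3$. In both, $t+h=n-4$.

The number $26000$ is not optimal, but the method needs long runs, and we do
not expect it to reach the small cases. It also depends on Chasles' theorem. So
it gives no information on the question of Lund, Purdy and Smith
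\cite[Problem 5]{LPS}, whether $n>13$ pseudolines can have fewer than $n/2$
ordinary points.

\end{document}
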